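# Multiple zeta values and the cohomology of $\mathcal A_g$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Hecke-trivial summand of $H_c^*(\mathcal A_g,\mathbb Q)$ for every $g$ and show that it is the Hodge realization of a mixed Tate motive over $\mathbb Z$. In degree $2g$ it is the regular representation of the motivic Lie algebra, truncated in degree $g$. Thus every mixed Tate motive over $\mathbb Z$ occurs in the cohomology of the moduli spaces of abelian varieties. We also determine the full rational cohomology of $\mathcal A_4$ and $\mathcal A_5$ with its mixed Hodge structure. This proves three conjectures of Pal and Payne and one of Brown, Chan, Galatius and Payne.

## 1. Introduction

Let $\mathcal A_g=\mathrm{Sp}_{2g}(\mathbb Z)\backslash\mathfrak H_g$, let $\mathbb E$ be the Hodge bundle, and put $\lambda_i=c_i(\mathbb E)$. Cohomology has rational coefficients unless indicated, and MHS means mixed Hodge structure.

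Mixed Tate motives over $\mathbb Z$ are the finite-dimensional graded modules over the free associative algebra
$$U=\mathbb Q\langle e_3,e_5,e_7,\dots\rangle ,$$
where $e_k$ has degree $k$ and lowers weights by $2k$ [DG]. Let $\mathcal R_g$ be the Hodge realization of $U/U_{>g}$, with $1$ placed in weight $2g$. It is denoted $(\mathcal U'_{\le g})^\vee(-g)$ in [PP]. For odd $k\geq 3$, let $E_k$ be the extension of $\mathbb Q(-k)$ by $\mathbb Q(0)$ with class $\zeta(k)$.

### Previous results

Hain [Ha] computed $H^*(\mathcal A_3)$. For $g\ge4$ the Betti numbers were not completely known. Hulek and Tommasi [HT] obtained partial results for $g=4$, and Taïbi [Ta] computed Euler characteristics.

Looijenga [Lo], and independently Nair, found the extensions $E_k$ in the stable cohomology of the Satake compactification. Brown, Chan, Galatius and Payne proved that $H^6_c(\mathcal A_3)\cong E_3$. They conjectured that $E_g$ is a subquotient of $H_c^{2g}(\mathcal A_g)$ for every odd $g\ge3$ [BCGP, Theorem 1.19, Conjecture 1.21]. Brown, Panzer and Portner [BPP] embedded the motivic Lie algebra in the weight zero part of $\bigoplus_g H_c^{2g}(\mathcal A_g,\mathbb R)$.

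Pal and Payne proved that the weight-graded pieces of $H_c^{2g}(\mathcal A_g)$ are at least as large as those of $\mathcal R_g$. They conjectured that $\mathcal R_g$ is a subquotient of $H_c^{2g}(\mathcal A_g)$, and proved this for $g\le 4$. They also conjectured the full MHS of $\mathcal A_4$ and $\mathcal A_5$. These are [PP, Conjectures 1.7–1.9].

### New results

Let $\mathcal M_g^n\subset H_c^n(\mathcal A_g)$ be the Hecke-trivial summand, defined in §2. It is a direct summand as an MHS.

**Theorem 1.** For every $g\ge1$ we have $\mathcal M_g^{2g}\cong\mathcal R_g$. Its highest-weight quotient $\mathbb Q(-g)$ is given by pairing with $\lambda_1\cdots\lambda_{g-1}$.

This proves [PP, Conjecture 1.7] in a stronger form, since the subquotient is a canonical direct summand. For odd $g\geq 3$, dividing $U/U_{>g}$ by all nonempty words other than $e_g$ gives $E_g$, which proves [BCGP, Conjecture 1.21].

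A graded $U$-module whose weights lie in an interval of length $2g$ is a quotient of a sum of shifts of $U/U_{>g}$. Hence the Hodge realization of every mixed Tate motive over $\mathbb Z$ is a quotient of a sum of Tate twists of some $H_c^{2g}(\mathcal A_g)$. In particular, the periods of the Hodge–Tate structures $\mathcal M^{2g}_g$ span all multiple zeta values over $\mathbb Q[(2\pi i)^{\pm1}]$.

**Theorem 2.** Every $\mathcal M_g^n$ is the Hodge realization of a mixed Tate motive over $\mathbb Z$, and
$$\sum_{g,n,w}\dim\operatorname{gr}^W_{2w}\mathcal M_g^n\;s^gt^nu^w=
\frac{\displaystyle\sum_{h\ge0}(st^2u)^h\prod_{0<i<h}\bigl(1+(t^2u)^i\bigr)}
{\displaystyle 1-\sum_{a\ge3\text{ odd}}(st^2)^a\prod_{3\le j<a,\ j\text{ odd}}\bigl(1+t^{2j-1}\bigr)} .$$

**Theorem 3.** For $g\le5$ we have $H_c^n(\mathcal A_g)=\mathcal M_g^n$. The nonzero groups for $g=4,5$ are
$$H_c^n(\mathcal A_4)\cong\begin{cases}E_3(-1)&n=8,\\ \mathbb Q(-n/2)&n=10,12,16,18,20,\\ \mathbb Q(-7)^2&n=14,\end{cases}$$
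$$H_c^n(\mathcal A_5)\cong\begin{cases}\mathcal R_5&n=10,\\ E_3(-3)&n=12,\\ \mathbb Q(0)&n=15,\\ \mathbb Q(-n/2)&n=14,26,28,30,\\ \mathbb Q(-n/2)^2&n=16,18,20,22,24.\end{cases}$$

This proves [PP, Conjectures 1.8 and 1.9]. Only Theorem 3 uses Arthur's classification. None of the proofs depends on [BCGP], [BPP] or [PP].

### Method

Silliman [Si] computed extensions in the cohomology of Hilbert modular varieties by restricting the Hodge bundle to the toroidal boundary. There it is glued from trivial bundles by constant arithmetic matrices, and the gluing data determine the extensions. Looijenga [Lo] used a related idea.

On the boundary of $\mathcal A_g$ only part of the Hodge bundle has this form, and its rank varies. In §5 we use this part to map the whole diagram of boundary strata to a diagram of Stiefel bundles over $\mathbb Q$. This realizes lifts of the multiples of $\lambda_g$ inside a mixed Tate motive. Sections 3 and 4 show that these lifts generate the Hecke-trivial summand under boundary maps, which are morphisms of MHS. Section 6 then obtains all iterated extensions from Looijenga's simple ones.

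## 2. Conventions

**The Hecke operator.** Put $\Gamma=\mathrm{Sp}_{2g}(\mathbb Z)$ and fix a prime $p$. The integral symplectic similitudes with multiplier $p$ form a single double coset $\Delta$. Each $\gamma\in\Delta$ defines a finite map $\Gamma(p)\backslash\mathfrak H_g\to\mathcal A_g$. The average of the pullbacks $\gamma^*$ over $\Gamma\backslash\Delta$ takes $\Gamma$-invariant values. It therefore defines an endomorphism $T_p$ of $H^*(\mathcal A_g)$ and of $H^*_c(\mathcal A_g)$.

Put $T=T_p^2$. The subscript "triv" denotes the generalized $1$-eigenspace of $T$, and
$$\mathcal M_g^n=H^n_c(\mathcal A_g)_{\rm triv}.$$
Proposition 3.4 shows that this is independent of $p$.

The same definition applies to the Satake and reductive Borel–Serre compactifications and to their unions of strata, compatibly with long exact sequences. In the algebraic cases $T$ is a morphism of MHS.

The group $\Gamma$ is transitive on rational isotropic flags of a given type. So the representatives of $\Gamma\backslash\Delta$ can be chosen to stabilize any given flag. Applying this to one isotropic subspace $V$ and passing to $V^\perp/V$, of dimension $2h$, gives a map from $\Gamma\backslash\Delta$ to the analogous set in genus $h$. This map is equivariant for the right action of $\mathrm{Sp}_{2h}(\mathbb Z)$, which is transitive on the target. Its fibres thus have equal size. Hence $T$ induces the genus $h$ operator $T$ on the Satake stratum $\mathcal A_h$.

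**Motives.** The total cohomology of a bounded complex of pairs of complex varieties has a functorial MHS [De]. We use the following facts from [DG, §§1–2].

* **(M1)** The functor $\operatorname{gr}^W$ identifies the tensor category of mixed Tate motives over $\mathbb Q$ with the finite-dimensional graded modules over a free Lie algebra. Its generators are $e_3,e_5,\dots$ and one element of degree $1$ for each prime. The motives over $\mathbb Z$ are those killed by the generators of degree $1$.
* **(M2)** The Hodge realization of this category is fully faithful, and its essential image is closed under subquotients [DG, 2.14]. We call an MHS in this image *motivic*.
* **(M3)** A bounded complex of smooth $\mathbb Q$-varieties with mixed Tate motives has motivic total cohomology.

**Toroidal compactifications** [AMRT, FC]. Fix $N\ge3$ and put $Y^\circ=\Gamma(N)\backslash\mathfrak H_g$. Let $Y$ be a smooth projective toroidal compactification with simple normal crossing boundary. Its closed strata $Y_\sigma$ are indexed by orbits of cones, with $Y_0=Y$. Resolving the extension by zero of $\mathbb Q_{Y^\circ}$ by the constant sheaves of the closed strata gives
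$$R\Gamma_c(Y^\circ)\simeq\operatorname{Tot}\Bigl(\bigoplus_\sigma R\Gamma(Y_\sigma)[-\dim\sigma]\Bigr).\tag{1}$$
This computes the MHS on $H_c^*(Y^\circ)$. We also write $\mathbb E$ for the canonical extension of the Hodge bundle to $Y$.

## 3. The Hecke-trivial summand as a vector space

Franke [Fr2] described the Hecke-trivial summand for general groups by invariant forms on Levi subgroups. We give a direct proof of the version we need, which also records the boundary maps.

### 3.1. Invariant forms

Let $C_a$ be the cone of positive definite real $a\times a$ matrices $q$. Put $D_a=C_a/\mathbb R_{>0}$ and $X_a=\mathrm{GL}_a(\mathbb Z)\backslash D_a$. With $\theta=q^{-1}dq$, set
$$\omega_j=\operatorname{tr}(\theta^{2j-1})\qquad(j\ge3\text{ odd}).$$
These forms descend to $D_a$. They vanish for $j>a$, since $\theta^{2a}=0$ by the Amitsur–Levitzki identity.

Invariant forms on a symmetric space are closed, and they form the cohomology ring of its compact dual. The following descriptions are classical.

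* The $\mathrm{GL}_a(\mathbb R)$-invariant forms on $D_a$ form the exterior algebra $\Lambda_a$ on the $\omega_j$ with $j\le a$. We write $\omega_J$ for its basis monomials.
* For even $a$, the $\mathrm{SL}_a(\mathbb R)$-invariant forms have one further generator, the Euler form.
* The $\mathrm{Sp}_{2h}(\mathbb R)$-invariant forms on $\mathfrak H_h$ form a ring $L_h$. It has as basis the products of Chern forms $\lambda_J=\prod_{i\in J}\lambda_i$, for $J\subset\{1,\dots,h\}$. For $h>0$ we have $\lambda_h^2=0$.

We put $\lambda_0=1$ and $\max\emptyset=0$. Then $\lambda_hL_h$ has as basis the $\lambda_J$ with $\max J=h$.

Consider the block diagonal maps $C_a\times C_b\to D_{a+b}$ and $C_a\times\mathfrak H_h\to\mathfrak H_{a+h}$, the latter being $(q,Z)\mapsto\operatorname{diag}(iq,Z)$. The respective pullbacks are
$$\omega_j\mapsto\omega_j\otimes1+1\otimes\omega_j,\qquad\lambda_i\mapsto1\otimes\lambda_i .\tag{2}$$
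For the second formula, the Hodge bundle becomes the sum of the Hodge bundle of $\mathfrak H_h$ and a bundle with curvature proportional to $\theta^2$, and $\operatorname{tr}\theta^{2j}=0$. The Euler form pulls back to a product of Euler forms, or to zero. Thus all these pullbacks descend to $D_a\times D_b$, respectively $D_a\times\mathfrak H_h$.

Let $D=D_{a_1}\times\dots\times D_{a_k}\times\mathfrak H_h$, the symmetric space of $H=\prod\mathrm{SL}_{a_i}\times\mathrm{Sp}_{2h}$. Its Borel–Serre partial compactification $\bar D$ is a manifold with corners [BS]. It has a face $N_Q(\mathbb R)\times D_Q$ for each rational parabolic $Q$, where $N_Q$ is the unipotent radical. The closure of this face is an $N_Q(\mathbb R)$-bundle over $\bar D_Q$.

Call a smooth form on $\bar D$ *reductive* if its pullback to each face comes from $D_Q$.

**Lemma 3.1.** Every $H(\mathbb R)$-invariant form $\omega$ on $D$ extends to a reductive form. The induced form on $D_Q$ is its restriction to the block diagonal.

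*Proof.* We may take $Q$ standard. Its corner is $N_Q(\mathbb R)\times D_Q\times[0,\infty)^m$, where the coordinates $t_i$ are the inverses of the simple roots on the split component $A_Q$. Invariance under $N_Q(\mathbb R)A_Q$ gives an expansion
$$\omega=\sum t^\beta\,\nu_\beta\wedge\frac{dt_J}{t_J}\wedge\eta .$$
Here $\nu_\beta$ runs through a basis of left-invariant forms on $N_Q(\mathbb R)$ of weight $\beta\in\mathbb Z_{\ge0}^m$, and the coefficients $\eta$ are forms on $D_Q$.

Restrict $\omega$ to the orbit of the Levi subgroup of the $i$-th maximal parabolic containing $Q$. This retains exactly the terms with $\beta_i=0$. On this orbit the centre of the Levi acts by scaling $t_i$. By the descent noted after (2), the restriction is killed by contraction with $t_i\partial/\partial t_i$.

So $i\in J$ implies $\beta_i\ge1$ in every nonzero term, and $\omega$ is smooth on the corner. Only the term with $\beta=0$ and $J=\emptyset$ survives pullback to $t=0$. ∎

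### 3.2. The reductive Borel–Serre compactification

Let $\hat{\mathcal A}$ be the reductive Borel–Serre compactification of $\mathcal A_g$. It is obtained from the Borel–Serre compactification by collapsing the unipotent factors of the faces. Its strata are
$$X_{a_1}\times\dots\times X_{a_k}\times\mathcal A_h,\qquad a_i\ge1,\quad a_1+\dots+a_k+h=g .$$
We index them by the subsets $I=\{a_1,a_1+a_2,\dots\}\subset\{1,\dots,g\}$. The closure $\hat{\mathcal A}_I$ of a stratum is its own reductive Borel–Serre compactification, and $\hat{\mathcal A}_I=\bigcap_{i\in I}\hat{\mathcal A}_{\{i\}}$.

Put $\Gamma_I=\prod\mathrm{GL}_{a_i}(\mathbb Z)\times\mathrm{Sp}_{2h}(\mathbb Z)$. Let $\mathcal F_I$ be the complex of $\Gamma_I$-invariant reductive forms on the corresponding $\bar D$. By Lemma 3.1 it contains
$$\mathcal I_I=\Lambda_{a_1}\otimes\dots\otimes\Lambda_{a_k}\otimes L_h .$$

**Lemma 3.2.** The complex $\mathcal F_I$ computes $H^*(\hat{\mathcal A}_I,\mathbb R)$, compatibly with restriction and with $T$.

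*Proof.* Reductive forms define a complex of sheaves on $\hat{\mathcal A}_I$. Order the strata so that each is preceded by those in its boundary, and filter by vanishing on the first $j$ strata. The graded piece for $Q$ embeds in the complex of forms on the arithmetic quotient of $\bar D_Q$ that pull back to zero on the boundary.

This embedding is onto. Indeed, compatible forms on the boundary faces of a manifold with corners always extend to the manifold. Locally one uses inclusion–exclusion over the coordinate projections, and globally a partition of unity. We can therefore extend one stratum at a time.

Each graded piece is thus a soft resolution of the extension by zero of the constant sheaf of a stratum. So the whole complex is an acyclic resolution of $\mathbb R$. It is natural for restrictions and for the pullbacks defining $T$. ∎

**Lemma 3.3.** The map $\mathcal I_I\to H^*(\hat{\mathcal A}_I,\mathbb R)_{\rm triv}$ is an isomorphism.

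*Proof.* Choose the representatives $\gamma$ to stabilize the standard flag of type $I$. They act on $D$ by isometries $m_\gamma$, which commensurate $\Gamma_I$ and fix $\mathcal I_I$. The operator $T$ is the average of the $(m_\gamma m_{\gamma'})^*$, so it fixes $\mathcal I_I$.

*Injectivity.* Suppose that $0\ne\omega\in\mathcal I_I$ and $\omega=d\eta$ with $\eta\in\mathcal F_I$. By Poincaré duality on the compact dual, there is an $H(\mathbb R)$-invariant form $\omega'$ such that $\omega\wedge\omega'$ is the volume form. The form $\eta\wedge\omega'$ is reductive. It vanishes on every codimension one face, because its degree exceeds $\dim D_Q$. Stokes' theorem on the quotient of $\bar D$ by a neat arithmetic subgroup of $H(\mathbb Q)$ then gives volume zero, a contradiction.

*Surjectivity.* Zucker [Zu, Theorem 1] proved that, for large finite $r$, the $L^r$ forms with $L^r$ differential give a fine resolution of the constant sheaf on the reductive Borel–Serre compactification of a neat arithmetic quotient. By regularization [GT], we may use measurable forms and distributional differentials. Taking invariants under a finite group, we obtain a complex of reflexive Banach spaces that computes $H^*(\hat{\mathcal A}_I,\mathbb R)$ and its operator $T$.

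Normalize every finite-level quotient of $D$ to have volume one. Then each $m_\gamma^*$ preserves norms, so $T$ is a contraction. The differential has closed range, since the cohomology is finite-dimensional. Hence $T$ is also a contraction on cohomology, and it has no nontrivial Jordan block at $1$.

Let $\alpha$ represent a $T$-fixed class. By the mean ergodic theorem, $\frac1n\sum_{j<n}T^j\alpha$ converges to a $T$-fixed form $\alpha_\infty$ in the same class. Strict convexity of $L^r$ shows that every $m_\gamma m_{\gamma'}$ fixes $\alpha_\infty$.

We may take $\gamma=\gamma'$ to be any matrix
$$\operatorname{diag}(p^{\epsilon_1},\dots,p^{\epsilon_g},p^{1-\epsilon_1},\dots,p^{1-\epsilon_g}),\qquad\epsilon_i\in\{0,1\}.$$
Every root of $H$ takes the value $p^{\pm2}$ on one of these $\gamma^2$. The stabilizer of $\alpha_\infty$ contains $\Gamma_I$, so it contains the $\mathbb Z[1/p]$-points of every root subgroup. Being closed, it contains $H(\mathbb R)$. A form invariant under $H(\mathbb R)$ and $\Gamma_I$ lies in $\mathcal I_I$. ∎

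### 3.3. Boundary maps

Let $a+h=g$ with $a\geq 1$. The stratum $X_a\times\mathcal A_h$ is open in the boundary of $\hat{\mathcal A}$. For $\alpha\in H^i_c(X_a)$, the cross product followed by the connecting homomorphism gives
$$\mu_\alpha:H^j_c(\mathcal A_h)\to H_c^{i+j+1}(\mathcal A_g).$$

For odd $a\ge3$, let $\Omega_a$ be the set of monomials $\omega_J$ with $\max J=a$. By (2) and Lemma 3.1, each $\omega\in\Omega_a$ vanishes on all boundary faces of $\bar D_a$. It thus defines a class in $H_c^*(X_a,\mathbb R)$ and an operator $\mu_\omega$.

**Proposition 3.4.** Each $\mu_\omega$ is injective on $\mathcal M^*_{g-a,\mathbb R}$, and there is a graded decomposition
$$\mathcal M^*_{g,\mathbb R}=\lambda_gL_g\ \oplus\bigoplus_{3\le a\le g,\ a\text{ odd}}\ \bigoplus_{\omega\in\Omega_a}\mu_\omega\bigl(\mathcal M^*_{g-a,\mathbb R}\bigr).$$

*Proof.* Form the total complexes of alternating restrictions
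$$\mathcal C_g=\bigoplus_I\mathcal I_I[-|I|]\ \subset\ \mathcal K_g=\bigoplus_I\mathcal F_I[-|I|].$$
By Lemma 3.2, $\mathcal K_g$ computes $H_c^*(\mathcal A_g,\mathbb R)$. Filtering by $|I|$ and applying Lemma 3.3 gives $H^*(\mathcal C_g)=\mathcal M^*_{g,\mathbb R}$.

Call a basis element $\omega_{J_1}\otimes\dots\otimes\omega_{J_k}\otimes\lambda_J$ of $\mathcal I_I$ *tight* if $\max J_i=a_i$ for all $i$ and $\max J=h$. Tight elements are cocycles by (2). We claim that they form a basis of $H^*(\mathcal C_g)$.

Filter $\mathcal C_g$ by the number of nonempty sets $J_i$. The associated graded differential splits a block into two, one of which is a $\mathrm{GL}$ block carrying the form $1$. So the graded complex decomposes according to $J$ and the sequence $J'_1,\dots,J'_m$ of nonempty sets.

Fix these data and sum over $g$. Put $A=\mathbb R[x]$, and record a block of size $a$ by $x^a$. The graded dual of the resulting complex is the iterated normalized bar complex computing
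$$\mathbb R\otimes^{\mathbf L}_A x^{\max J'_1}A\otimes^{\mathbf L}_A\cdots\otimes^{\mathbf L}_A x^{\max J'_m}A\otimes^{\mathbf L}_A x^{\max J}A .$$
The $\mathrm{GL}$ blocks carrying $1$ are the bar factors $xA$. Each ideal here is isomorphic to $A$ as a bimodule. So the homology is one-dimensional, spanned by the tensor product of the generators. This is dual to the tight element, which proves the claim.

The tight elements with $k=0$ span $\lambda_gL_g$. The others are the elements $\omega\otimes c$, where $\omega\in\Omega_a$ and $c$ is tight in genus $g-a$.

The subcomplex of $\mathcal K_g$ indexed by the sets $I\ni a$ computes $H_c^{*-1}(X_a\times\mathcal A_{g-a},\mathbb R)$. Up to sign, its inclusion induces the connecting homomorphism, and $\omega\otimes c$ represents the cross product in it. Hence $[\omega\otimes c]=\pm\mu_\omega[c]$. ∎

## 4. The boundary maps respect Hodge structures

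The following compatibility is in the spirit of Harris and Zucker [HZ].

**Proposition 4.1.** For $\alpha\in H_c^i(X_a,\mathbb Q)$, the map $\mu_\alpha$ is a morphism of MHS.

*Proof.* Pullback to level $N$ is an injective morphism of MHS. The pullback of $\mu_\alpha(\beta)$ is a sum of $\Gamma$-translates of the analogous class for the standard maximal parabolic $P$ at level $N$. It therefore suffices to treat that one connecting map.

Let $\Gamma_P=P\cap\Gamma(N)$, and let $\Gamma_a\subset\mathrm{GL}_a(\mathbb Z)$ be the principal congruence subgroup of level $N$. Put $\mathsf C=\Gamma_a\backslash C_a$. Let $S$ be the Satake stratum of level $N$ belonging to $P$, with closure $\bar S$ and boundary $\partial S$. Consider
$$Y^\circ\xleftarrow{\ \rho\ }\Gamma_P\backslash\mathfrak H_g\xrightarrow{\ \pi\ }\mathsf C\times S,$$
where
$$\pi\begin{pmatrix}Z_1&Z_{12}\\ Z_{12}^t&Z_2\end{pmatrix}=\bigl(\operatorname{Im}Z_1-\operatorname{Im}Z_{12}(\operatorname{Im}Z_2)^{-1}\operatorname{Im}Z_{12}^t,\ Z_2\bigr).$$
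The map $\rho$ is a covering, and $\pi$ is proper with nilmanifold fibres.

The corner of $P$ modulo $\Gamma_P$ is the product of its face with $[0,\infty)$. It maps to the Borel–Serre compactification by a local homeomorphism that is injective on this face. So the connecting map is
$$\beta\mapsto\rho_!\pi^*(\alpha'\times\beta),\tag{3}$$
where $\alpha'\in H_c^{i+1}(\mathsf C)$ is the product of the pullback of $\alpha$ with a generator of $H^1_c(\mathbb R_{>0})$.

We now compute (3) in the toroidal chart of $P$ [AMRT, Ch. III]. Let $\Sigma$ be the fan at $P$. The quotient of its torus embedding by the compact torus is a manifold with corners. Let $(C_a)_\Sigma$ be the interior of the closure of $C_a$ in it, and put $\bar{\mathsf C}=\Gamma_a\backslash(C_a)_\Sigma$. Our diagram extends to
$$Y\xleftarrow{\ \rho\ }Y_P\xrightarrow{\ \pi\ }\bar{\mathsf C}\times S .$$
Here $\rho$ is a local isomorphism, $\pi$ is proper, and the strata of $Y_P$ are the preimages of the faces of $\bar{\mathsf C}$. Thus $\rho_!$ and $\pi^*$ act on the resolutions by closed strata as in (1).

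Call a cone of $\Sigma$ *inner* if it meets $C_a$. The corresponding closed face of $\bar{\mathsf C}$ is compact. The constant functions on these faces give a map
$$K^\bullet:=\bigoplus_{\sigma\text{ inner mod }\Gamma_a}\mathbb Q[-\dim\sigma]\longrightarrow R\Gamma_c(\mathsf C).$$

This map is a quasi-isomorphism. To see this, first omit the quotient by $\Gamma_a$. The relative interiors of the inner cones form a locally finite partition of $C_a$ into open cells. So the source, like the target, has cohomology $H^*_c(C_a)$, which is $\mathbb Q$ in top degree. A maximal cone corresponds to a corner point and maps to a generator. Since $\Gamma_a$ acts freely on $C_a$ and on the inner cones, taking derived coinvariants gives the assertion.

The inner cones modulo $\Gamma_a$ index the strata $Y_\sigma$ whose image in the Satake compactification is $\bar S$. For such $\sigma$, the map $\rho$ identifies the closed stratum of $Y_P$ with the preimage of $S$ in $Y_\sigma$. Under this identification $Z_2$ is the algebraic projection to $S$. Therefore (3) is induced by the map
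$$K^\bullet\otimes R\Gamma(\bar S,\partial S)\longrightarrow\operatorname{Tot}\Bigl(\bigoplus_\sigma R\Gamma(Y_\sigma)[-\dim\sigma]\Bigr)\tag{4}$$
whose components are the pullbacks along $Y_\sigma\to\bar S$.

Finally, (4) comes from a morphism of diagrams of pairs of projective varieties. Take all $\sigma$ such that $Y_\sigma$ maps into $\bar S$; these index a subcomplex of (1). Map $(Y_\sigma,\emptyset)$ to $(\bar S,\partial S)$ if $\sigma$ is inner, and to the acyclic pair $(\partial S,\partial S)$ otherwise. It follows that (4) induces a morphism of MHS
$$H^*(K^\bullet)\otimes H_c^*(S)\to H_c^*(Y^\circ),$$
where $H^*(K^\bullet)$ has type $(0,0)$. ∎

## 5. The Hodge bundle on the boundary

**Lemma 5.1.** For each $\sigma$ there are a $\mathbb Q$-vector space $V_\sigma$ and a subbundle
$$V_\sigma\otimes\mathcal O_{Y_\sigma}\hookrightarrow\mathbb E^\vee|_{Y_\sigma},$$
where $\dim V_\sigma$ is the generic torus rank on $Y_\sigma$. For $Y_\tau\subset Y_\sigma$, these subbundles are related by a $\mathbb Q$-linear inclusion $V_\sigma\hookrightarrow V_\tau$. The inclusions are compatible with composition.

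*Proof.* The variety $Y$ is covered by the toric charts attached to the rational Lagrangian subspaces $V$. On such a chart, the Lie algebra $\mathbb E^\vee$ of the semiabelian scheme is the trivial bundle $V\otimes\mathcal O$. A cone $\sigma$ consists of positive semidefinite elements of $\operatorname{Sym}^2V_{\mathbb R}$. Let $V_\sigma\subset V$ be the smallest rational subspace with $\sigma\subset\operatorname{Sym}^2V_{\sigma,\mathbb R}$.

On the open stratum, $V_\sigma$ is the rational cocharacter space of the torus part. This description is intrinsic, so the spaces $V_\sigma$ glue to a local system inside $\mathbb E^\vee|_{Y_\sigma}$.

Its monodromy preserves a lattice and is trivial modulo $N$. It also fixes the sum of the primitive generators of $\sigma$, which is positive definite. So the monodromy group is finite and torsion-free, hence trivial. The inclusions are visible in the charts. They are compatible with composition because they are inclusions of subbundles. ∎

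Put $d=\dim\mathcal A_g$. Pairing with the monomials in the $\lambda_i$ of cohomological degree $2d-n$ gives a morphism of MHS
$$\operatorname{taut}:H_c^n(\mathcal A_g)\to\bigoplus\mathbb Q(-n/2),$$
which is zero for odd $n$. The Chern forms are invariant, so $\operatorname{taut}\circ\,T=\operatorname{taut}$. Hence $\operatorname{taut}$ factors through the projection to $\mathcal M_g^n$. Let $b_g^n$ be the dimension of the degree $n$ part of $\lambda_gL_g$.

**Proposition 5.2.** There are a motivic MHS $\mathcal N^n$ and a morphism $\mathcal N^n\to\mathcal M^n_g$ whose composite with $\operatorname{taut}$ has rank at least $b_g^n$.

*Proof.* We may assume $n\le 2d$. Take $m>g+d+1$. Let $B_0$ be the Grassmannian of $g$-planes in $\mathbb Q^m$, with tautological subbundle $\mathcal S$. Let $B_\sigma\to B_0$ be the bundle of injective linear maps $V_\sigma\to\mathcal S$. By Lemma 5.1, the $B_\sigma$ form a diagram of smooth varieties over $\mathbb Q$ of the same shape as the $Y_\sigma$. Put
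$$\mathcal N^n=H^n\operatorname{Tot}\Bigl(\bigoplus_\sigma R\Gamma(B_{\sigma,\mathbb C})[-\dim\sigma]\Bigr).$$

Each $B_\sigma$ is obtained from $B_0$ by repeatedly taking the complement of a subbundle in a vector bundle. Its motive is mixed Tate, by homotopy invariance and the Gysin triangle. So $\mathcal N^n$ is motivic by (M3).

Let $Y'_\sigma\to Y_\sigma$ be the bundle of injective maps $\mathbb E^\vee\to\mathcal O^m$. Its fibres are $2(m-g)$-connected, so we may replace $Y_\sigma$ by $Y'_\sigma$ in (1) in degrees at most $2d$. Lemma 5.1 gives a morphism of diagrams $Y'_\sigma\to B_{\sigma,\mathbb C}$ pulling $\mathcal S$ back to $\mathbb E^\vee$. We obtain a morphism $\mathcal N^n\to H_c^n(Y^\circ)$. Compose it with the trace to $\mathcal A_g$ and the projection to $\mathcal M^n_g$.

The variety $B_\sigma$ is also a Grassmann bundle over the $2(m-g)$-connected variety of injections $V_\sigma\to\mathbb Q^m$. Hence $H^l(B_\sigma)$ is pure of weight $l$ for $l\le2d$. Consider the spectral sequence
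$$E_1^{k,l}=\bigoplus_{\dim\sigma=k}H^l(B_\sigma)\Longrightarrow\mathcal N^{k+l}.$$
By weights, all differentials out of $E_r^{0,n}$ vanish for $r\ge2$.

Let $f$ be a polynomial in Chern classes of cohomological degree $n-2g$. The class $(c_gf)(\mathcal S^\vee)\in E_1^{0,n}$ is killed by $d_1$, because $\mathcal S$ has a nowhere vanishing section on $B_\sigma$ for $\sigma\ne0$. So it lifts to $\mathcal N^n$. The image of this lift in $H_c^n(Y^\circ)$ maps to $\lambda_gf(\lambda)\in H^n(Y)$. Its pairing with a monomial $f'(\lambda)$ is therefore
$$\int_Y\lambda_g\,f(\lambda)f'(\lambda).$$

By Mumford's proportionality theorem [Mu], this is a fixed nonzero multiple of the same integral on the compact dual. By Poincaré duality in $L_g$, the resulting pairing of $f$ with $f'$ has rank $b_g^n$. ∎

**Proof of Theorem 2.** By Proposition 4.1, each $\mu_\omega$ is a morphism of real MHS. It raises the degree by at least $6$, and $H_c^j$ has weights at most $j$. So the images of the $\mu_\omega$ in degree $n$ lie in $W_{n-6}$ and are killed by $\operatorname{taut}$.

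By Proposition 3.4 their sum has codimension $b_g^n$ in $\mathcal M^n_{g,\mathbb R}$. By Proposition 5.2 it is therefore the whole kernel of $\operatorname{taut}$ on $\mathcal M^n_{g,\mathbb R}$. We obtain an exact sequence of real MHS
$$0\to\bigoplus_{a}\bigoplus_{\omega\in\Omega_a}\mathcal M_{g-a,\mathbb R}^{\,n-1-\deg\omega}\xrightarrow{(\mu_\omega)}\mathcal M^n_{g,\mathbb R}\xrightarrow{\operatorname{taut}}\mathbb R(-n/2)^{b_g^n}\to0 .\tag{5}$$
Moreover, $\mathcal N^n_{\mathbb R}$ surjects onto the last term. The generating function follows from (5).

We prove the remaining assertion by induction on $g$, starting from $\mathcal M_0^0=\mathbb Q$. Each $\mu_\omega$ is a real linear combination of maps $\mu_\alpha$ with $\alpha$ rational. Compose these maps with the projection to $\mathcal M_g^n$. They have images in $W_{n-1}$, since they raise the degree.

By (5), $W_{n-1}\mathcal M^n_g$ is then a quotient of a finite direct sum of groups $\mathcal M_h^j$ with $h<g$. The group $\mathcal M_g^n$ is a quotient of the direct sum of these groups and $\mathcal N^n$. So it is motivic by (M2).

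The generators of degree $1$ in (M1) kill $\operatorname{gr}^WW_{n-1}\mathcal M^n_g$ by induction. They kill $\operatorname{gr}^W_n\mathcal M^n_g$ because $\operatorname{gr}^W_{n-2}\mathcal M^n_g=0$. So the motive is a mixed Tate motive over $\mathbb Z$. ∎

## 6. Degree $2g$

By Theorem 2,
$$\mathcal M_h^n=0\quad\text{for }n<2h.\tag{6}$$
Let $M_g$ be the graded $U_{\mathbb R}$-module $\operatorname{gr}^W\mathcal M_{g,\mathbb R}^{2g}$. By (5) and (6),
$$M_g=\mathbb Rv_g\oplus M_g',\qquad M_g'\cong\bigoplus_{3\le a\le g,\ a\text{ odd}}M_{g-a}.\tag{7}$$
Here $v_g$ spans the part of weight $2g$, and $M_g'$ is the part of lower weight. The isomorphism is given by the maps $\mu_{\omega_a}$, and it is $U$-linear by (M2). We will show that $v_g$ generates $M_g$.

We use the following theorem of Charney–Lee [ChLe], Chen–Looijenga [ChLo] and Looijenga [Lo].

> Fix $g$ and take $G$ large. In degrees at most $2g$, the ring $H^*(\mathcal A_G^{\rm Sat})$ is the symmetric algebra on sub-MHS $E'_j\subset H^{2j}$, for $j$ odd. Here $E'_1=\mathbb Q(-1)$, and for $j\ge3$ the structure $E'_j$ is a nonsplit extension of $\mathbb Q(-j)$ by $\mathbb Q(0)$. The line $F^jE'_{j,\mathbb C}$ is spanned by the Goresky–Pardon class [GP], which pulls back to $\operatorname{ch}_j(\mathbb E)$ on a toroidal compactification.

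In these degrees we can therefore write
$$\operatorname{gr}^WH^*(\mathcal A_G^{\rm Sat})=\mathbb Q[x_1,x_3,x_5,\dots;z_3,z_5,\dots].$$
Both $x_j$ and $z_j$ have degree $2j$. The class $z_j$ has weight $0$. The class $x_j$ has weight $2j$ and pulls back to $(j-1)!\operatorname{ch}_j(\mathbb E)$.

Define $\ell_k$, of degree $2k$, by $\sum_k\ell_k=\exp\bigl(\sum_jx_j\bigr)$. The positive even Chern characters of $\mathbb E$ vanish on a toroidal compactification, since they are represented by the corresponding invariant forms [Mu], which are zero. So $\ell_k$ pulls back to $\lambda_k$.

The next lemma extends the comparison with the stable Satake compactification made for $g=3$ in [BCGP].

**Lemma 6.1.** Let
$$K_g=\ker\bigl(H^{2g}(\mathcal A_G^{\rm Sat})_{\rm triv}\to H^{2g}(\mathcal A_{g-1}^{\rm Sat})_{\rm triv}\bigr).$$
Then $K_g$ embeds in a quotient of $\mathcal M_g^{2g}$, and $\ell_g\in\operatorname{gr}^W_{2g}K_g$. After rescaling $v_g$, the elements $v_g$ and $\ell_g$ have the same image in the associated graded of this quotient.

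*Proof.* There are exact sequences
$$\mathcal M_h^{2g}\to H^{2g}(\mathcal A_h^{\rm Sat})_{\rm triv}\to H^{2g}(\mathcal A_{h-1}^{\rm Sat})_{\rm triv}.$$
By (6), those with $h>g$ show that $H^{2g}(\mathcal A_G^{\rm Sat})_{\rm triv}$ embeds in $H^{2g}(\mathcal A_g^{\rm Sat})_{\rm triv}$. The sequence with $h=g$ then embeds $K_g$ in the image of $\mathcal M_g^{2g}$.

By Borel [Bo], the odd Chern characters are algebraically independent in the stable cohomology of $\mathcal A_G$. So $\operatorname{gr}^W_{2g}H^{2g}(\mathcal A_G^{\rm Sat})$ injects into the span of the invariant forms in $H^{2g}(\mathcal A_G)$. In particular, $T$ fixes $\ell_g$.

Choose a toroidal stratum $Y_\sigma$ in genus $G$ that maps onto $\mathcal A_{g-1}^{\rm Sat}$. By Lemma 5.1, $\mathbb E^\vee|_{Y_\sigma}$ has a trivial subbundle of corank $g-1$. Hence $\lambda_g|_{Y_\sigma}=0$. The map
$$\operatorname{gr}^W_{2g}H^{2g}(\mathcal A_{g-1}^{\rm Sat})\to H^{2g}(Y_\sigma)$$
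is injective [De, 8.2.5], so $\ell_g$ restricts to zero on $\mathcal A_{g-1}^{\rm Sat}$. Exactness of $\operatorname{gr}^W$ gives $\ell_g\in\operatorname{gr}_{2g}^WK_g$.

The last assertion holds because $\ell_g\neq0$ and $\operatorname{gr}^W_{2g}\mathcal M_g^{2g}$ is one-dimensional. ∎

Let $U_+$ be the augmentation ideal of $U_{\mathbb R}$.

**Lemma 6.2.** For odd $k$ with $3\le k\le g$, we have $e_kv_g\notin U_+^2v_g$.

*Proof.* For odd $j\le g$, compose the inclusion of $K_j$ with the projection to the indecomposables $E'_j$. It sends $\ell_j$ to $x_j$. It is surjective, because $E'_j$ is nonsplit when $j\geq 3$. By Lemma 6.1 and Theorem 2, $E'_j$ comes from a mixed Tate motive over $\mathbb Z$.

Thus the $e_k$ act by derivations on $\mathbb Q[x;z]$ in degrees at most $2g$. Since $E_k'$ is nonsplit, we can rescale $z_k$ so that
$$e_k=z_k\,\partial/\partial x_k .$$
Then $e_k\ell_g=z_k\ell_{g-k}$ is nonzero and linear in the variables $z$. On the other hand, $U_+^2\ell_g$ lies in the square of the ideal $(z_3,z_5,\dots)$. So $e_k\ell_g\notin U_+^2\ell_g$.

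By Lemma 6.1, every element of $U_{\mathbb R}$ that kills $v_g$ also kills $\ell_g$. The lemma follows. ∎

**Proof of Theorem 1.** We show by induction on $g$ that $M_g=U_{\mathbb R}v_g$. Write $M'_{g,k}$ for the part of $M_g'$ of weight $2g-2k$.

By (7) and the induction hypothesis, $M_g'$ is generated by one element of $M'_{g,k}$ for each odd $k$ with $3\le k\le g$. Thus $(M_g'/U_+M_g')_k$ has dimension at most one for those $k$, and vanishes for all other $k$.

We now show by induction on $k\ge1$ that $M'_{g,k}=U_{\mathbb R,k}v_g$. If this holds below $k$, then
$$(U_+M_g')_k=(U_+^2)_k\,v_g .$$
By Lemma 6.2, the quotient of $M'_{g,k}$ by this subspace is either zero or spanned by $e_kv_g$. This completes both inductions.

We may take $v_g$ rational. All weights are nonnegative, so $U_{>g}$ kills $v_g$. We obtain a surjection
$$U/U_{>g}\to\operatorname{gr}^W\mathcal M_g^{2g}.$$
The dimensions of both sides satisfy the recursion
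$$n_g=1+\sum_{3\le a\le g,\ a\text{ odd}}n_{g-a},$$
on the left by counting words and on the right by (7). So the surjection is an isomorphism, and $\mathcal M_g^{2g}\cong\mathcal R_g$ by (M1).

Finally, $\lambda_1\cdots\lambda_g\ne0$ in $L_g$. The proof of Proposition 5.2 therefore shows that pairing with $\lambda_1\cdots\lambda_{g-1}$ is nonzero on $\mathcal M_g^{2g}$. It gives the highest-weight quotient. ∎

## 7. Genus at most five

We use the following results on automorphic representations. They are applied to $\mathcal A_g$ in a similar way in [Ta] and [CPT]. "Level one" means unramified at every finite place.

1. The group $H^*(\mathcal A_g,\mathbb C)$ is Hecke-equivariantly the relative Lie algebra cohomology of the space of level one automorphic forms on $\mathrm{Sp}_{2g}$ whose generalized infinitesimal character is that of the trivial representation [Fr1, Theorem 18].
2. Every irreducible automorphic representation is a constituent of one induced from a cuspidal representation of a Levi subgroup [La].
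3. A level one cuspidal representation of $\mathrm{Sp}_{2h}$ has the same standard Satake parameters and infinitesimal character as an isobaric sum of level one cuspidal representations of general linear groups, not necessarily unitary ([Ar]; see [CL, Ch. 6]).
4. The only algebraic level one cuspidal representation of any $\mathrm{PGL}_m$ with motivic weight at most $10$ is the trivial representation of $\mathrm{PGL}_1$ [CL, Theorem F].

In (4), *algebraic* means that the infinitesimal character has entries in $\frac12\mathbb Z$ with integral differences. The *motivic weight* is twice the largest entry.

**Proof of Theorem 3.** Let $g\le5$. For $\gamma,\gamma'\in\Delta$ the matrix $p^{-1}\gamma\gamma'$ is symplectic. So $T$ belongs to the spherical Hecke algebra of $\mathrm{Sp}_{2g}(\mathbb Q_p)$, and it acts by $1$ on the trivial representation. It is its own transpose, because $p\Delta^{-1}=\Delta$. By Poincaré duality, it suffices to show that $1$ is its only eigenvalue on $H^*(\mathcal A_g,\mathbb C)$.

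By result 1, every eigenvalue occurs in an irreducible level one automorphic representation $\Pi$ with standard infinitesimal character $\{-g,\dots,g\}$. By results 2 and 3, the standard parameters of $\Pi$ are those of an isobaric sum of level one cuspidal representations $\pi_i$ of general linear groups.

The infinitesimal character of each $\pi_i$ consists of integers in $[-5,5]$. By Clozel's purity lemma [Cl, Lemme 4.9], it is symmetric about its mean. So the twist of $\pi_i$ with trivial central character is algebraic of motivic weight at most $10$.

By result 4, the $\pi_i$ are the characters $|\cdot|^m$ with $-g\le m\le g$. Thus $\Pi_p$ has the Satake parameter of the trivial representation, and $H^n_c(\mathcal A_g)=\mathcal M_g^n$.

Theorem 2 now gives all the weight-graded pieces. For $g=4,5$, the only groups that are not pure are $H_c^8(\mathcal A_4)$, $H_c^{10}(\mathcal A_5)$ and $H_c^{12}(\mathcal A_5)$. By Theorem 1, the first two are $\mathcal R_4=E_3(-1)$ and $\mathcal R_5$.

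For the third, consider the morphism of MHS
$$\cup\,\lambda_1:H_c^{10}(\mathcal A_5)(-1)\to H_c^{12}(\mathcal A_5).$$
On the complex $\mathcal K_5$ it is multiplication by the form $\lambda_1$. It acts on the tight basis by
$$\lambda_5\mapsto\lambda_1\lambda_5,\qquad\omega_3\otimes\lambda_2\mapsto\omega_3\otimes\lambda_1\lambda_2,\qquad\omega_5\otimes1\mapsto0 .$$
The two nonzero images form the tight basis in degree $12$, and $\omega_5\otimes1$ spans $W_0H^{10}_c(\mathcal A_5,\mathbb R)$. Hence
$$H^{12}_c(\mathcal A_5)\cong(\mathcal R_5/W_0)(-1)\cong E_3(-3).\qquad∎$$
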